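# Termination of the Bergman expansion: homogeneous Kähler metrics and toric metrics on projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Tian–Yau–Zelditch–Catlin expansion of every locally homogeneous Kähler metric is a polynomial. This settles two conjectures of Ebenfelt, Xiao and Xu on Bergman and Szegő logarithmic flatness. Conversely, we prove that a toric metric on $\mathbb{CP}^n$ whose expansion terminates is Fubini–Study. This gives the Lu–Tian conjecture for toric metrics, and the Ramadanov conjecture for complete Reinhardt domains in every dimension.

## 1. Known and new results

Let $(L,h)$ be a positive line bundle inducing a Kähler metric $g$ on an $n$-manifold $M$, and let $S$ be the unit circle bundle of $L^*$. Write the asymptotic expansions of the Bergman functions of $L^k\otimes K_M$ and of $L^k$ as
$$\pi^{-n}\sum_{j\ge0}a_j^\epsilon\,k^{n-j},\qquad \epsilon=0\ \text{ and }\ \epsilon=1\ \text{ respectively}.$$
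The $a_j^\epsilon$ are universal polynomials in the curvature and its covariant derivatives, so they are defined for every Kähler metric.

*Logarithmic flatness* of $S$ means that the coefficient of the logarithm in the boundary expansion of the Bergman or Szegő kernel vanishes to infinite order. The Szegő kernel is taken for the measure induced by $g$. There are two criteria.

* $S$ is Bergman logarithmically flat if and only if $a^0_j\equiv0$ for all $j\ge n+2$ [EXX1].
* $S$ is Szegő logarithmically flat if and only if $a^1_j\equiv0$ for all $j\ge n+1$ [LT, EXX2, PS].

Both are local, since they can be applied on coordinate balls. We solve these infinite systems in two cases.

**Homogeneous metrics.** Both kinds of flatness are known for *compact* locally homogeneous manifolds [EXX1, EXX2], extending [EZ], and for locally Hermitian symmetric metrics [EXX2]. For the Bergman metric of a bounded homogeneous domain, the kernels were computed in [IPY]. Ebenfelt, Xiao and Xu conjectured Bergman logarithmic flatness for all locally homogeneous metrics [EXX1, end of §1]. They conjectured Szegő logarithmic flatness for all homogeneous metrics [EXX2, Conjecture 4.11].

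**Theorem A.** *If $g$ is locally homogeneous, then $a_j^0\equiv a_j^1\equiv0$ for all $j>n$. Hence both conjectures hold, with no compactness or completeness assumption.*

The range $j>n$ is sharp, as $\mathbb{CP}^n$ shows.

**Rigidity.** Lu and Tian conjectured that a Szegő logarithmically flat metric in the Fubini–Study class of $\mathbb{CP}^n$ is Fubini–Study up to an automorphism. They proved this for $n=1$ and near the Fubini–Study metric [LT]. Rigidity near the standard metrics of compact Hermitian symmetric spaces is proved in [LPZ] (Szegő) and [LS] (Bergman). The next theorem assumes torus symmetry and no closeness.

**Theorem B.** *Let $g$ be a Kähler metric on $\mathbb{CP}^n$ invariant under the standard compact $n$-torus. Suppose that, for $\epsilon=0$ or $\epsilon=1$, we have $a_j^\epsilon\equiv0$ for all sufficiently large $j$. Then $g$ is a multiple of the Fubini–Study metric, up to a diagonal automorphism.*

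**Corollary C.** *Let $\Omega\subset\mathbb C^N$, $N\ge2$, be a smoothly bounded, strongly pseudoconvex, complete Reinhardt domain. If $\partial\Omega$ is Bergman logarithmically flat, then $\Omega=\{\sum c_i|z_i|^2<1\}$ for some $c_i>0$.*

This is the Ramadanov conjecture for such domains. The case $N=2$ is due to Nakazawa [Na]. We do not settle the Lu–Tian or Ramadanov conjectures without symmetry.

The proof of Theorem A is an induction by Kähler reduction along abelian ideals. The use of such ideals, and the grading in §3.6, are modelled on Gindikin, Piatetski-Shapiro and Vinberg [GPV]. The classification of homogeneous Kähler manifolds is not used.

Throughout, $c$ denotes positive constants independent of $k$.

## 2. A reduction formula

Let $\phi$ be smooth and strictly plurisubharmonic on a pseudoconvex domain in $\mathbb C^n$, and put $\omega=\frac i2\partial\bar\partial\phi$. Let $\alpha$ be smooth and real, with $i\partial\bar\partial\alpha\ge-C\omega$. Write $K[W]$ for the diagonal Bergman kernel with weight $W$ against Lebesgue measure. By [EXX1, Proposition 5.1], locally in $C^\infty$,
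$$\frac{\pi^nK[e^{-k\phi-\alpha}]\,e^{-k\phi-\alpha}}{\det(\phi_{i\bar j})}\sim Q_{\phi,\alpha}(k)=k^n+q_1k^{n-1}+q_2k^{n-2}+\cdots.\tag{1}$$
The $q_j$ are local biholomorphic invariants of the forms $\omega$ and $i\partial\bar\partial\alpha$. The proof, which follows [BBS], gives remainders that are uniform in compact smooth families of weights. For $\alpha=-\epsilon\log\det(\phi_{i\bar j})$ we have $q_j=a_j^\epsilon$.

Now take coordinates $(w,x)\in\mathbb C^r\times\mathbb C^{n-r}$, and suppose that $\phi$ and $\alpha$ depend only on $y=\operatorname{Im}w$ and $x$. We work near $(y_0,x_0)$ and call the $x$-space $X$. Put
$$\xi=\nabla_y\phi,\qquad h=D^2_y\phi,\qquad u=\langle\xi,y\rangle-\phi,\qquad \beta=\alpha+\tfrac12\log\det h .$$
We regard these as functions of $(\xi,x)$ near $(\xi_0,x_0)$.

The matrix $(-u_{x_i\bar x_j})$ is the Schur complement of $(\phi_{w_i\bar w_j})$ in the Levi matrix of $\phi$. So
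$$\omega_\xi=-\tfrac i2\partial\bar\partial_x u(\xi,\cdot)$$
is the quotient Kähler metric on $X$. Set $p(\xi)=\det(-u_{x_i\bar x_j})(\xi,x_0)$.

Suppose that
$$\gamma(w,x)=(Aw+b(x),\gamma x),\qquad A\in GL_r(\mathbb R),\tag{2}$$
is a holomorphic isometry. Then $\phi\circ\gamma-\phi$ is pluriharmonic and independent of $\operatorname{Re}w$. It therefore equals $\langle v,y\rangle$, with $v$ constant, plus a pluriharmonic function of $x$. It follows that $\gamma$ acts on $\xi$ by the affine map $\gamma\xi=A^{-T}(\xi+v)$, and that
$$u\circ\gamma-u\ \text{ is affine in $\xi$ and pluriharmonic in $x$},\qquad \gamma^*\omega_{\gamma\xi}=\omega_\xi.\tag{3}$$

Fix a small ball $U$ about $y_0$, and much smaller balls $\Xi$ and $X_0$ about $\xi_0$ and $x_0$. On $\Xi\times X_0$, Laplace's method gives
$$W_k(\xi,x):=\int_Ue^{k\langle\xi,y\rangle-k\phi(y,x)-\alpha(y,x)}dy\sim\Big(\frac{2\pi}k\Big)^{r/2}e^{ku-\beta}\Big(1+\sum_{j\ge1}\frac{\ell_j(\xi,x)}{k^j}\Big).$$

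**Lemma 1.** *Suppose that the $\ell_j$ are constant and that $Q'=Q_{-u(\xi,\cdot),\beta(\xi,\cdot)}$ is independent of $(\xi,x)$. Then, at the base point,*
$$Q_{\phi,\alpha}(k)\sim c\,Q'(k)\mathcal J(k),\qquad \mathcal J(k)=k^re^{-k\phi(y_0,x_0)}\int_\Xi \frac{e^{k\langle\xi,y_0\rangle}p(\xi)}{W_k(\xi,x_0)}\,d\xi .$$
*If in addition $\phi(\cdot,x_0)$ is quadratic, $\alpha(\cdot,x_0)$ is affine and $p$ is constant, then $Q_{\phi,\alpha}=k^rQ'$.*

*Proof.* Apply (1) on $(\mathbb R^r+iU)\times X_0$. The Fourier transform in $\operatorname{Re}w$ and Plancherel's theorem give the classical formula
$$K[e^{-k\phi-\alpha}](y_0,x_0)=c\,k^r\int_{\mathbb R^r}e^{k\langle\xi,y_0\rangle}K[W_k(\xi,\cdot)](x_0)\,d\xi .$$

Let $\xi\notin\Xi$, and fix a small $\varepsilon>0$. Suppose that $y$ is within $\varepsilon/2$ of $y_0+\varepsilon\frac{\xi-\xi_0}{|\xi-\xi_0|}$ and that $|x-x_0|<\varepsilon^2$. Then
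$$\langle\xi,y-y_0\rangle-\phi(y,x)+\phi(y_0,x_0)\ge\tfrac\varepsilon2|\xi-\xi_0|-C\varepsilon^2\ge\tfrac\varepsilon4|\xi-\xi_0| .$$
This bounds $W_k$ from below. By the sub-mean value inequality, the integrand is at most $Ce^{k\phi(y_0,x_0)-k\varepsilon|\xi-\xi_0|/4}$. So the complement of $\Xi$ is negligible.

For $\xi\in\Xi$, the weight $W_k$ equals a function of $k$ times $e^{ku-\beta}(1+O(k^{-\infty}))$. Diagonal kernels are monotone in the weight, so (1) gives, uniformly in $\xi$,
$$\pi^{n-r}K[W_k(\xi,\cdot)](x_0)\,W_k(\xi,x_0)\sim p(\xi)Q'(k).$$
This proves the first claim. Under the additional hypotheses both integrals are Gaussian, so $\mathcal J\sim ck^r$. The constant is fixed because $Q_{\phi,\alpha}$ and $Q'$ are monic. ∎

## 3. Proof of Theorem A

A *homogeneous datum* consists of germs $\phi,\alpha$ as above at a point $o$, together with:

* a Lie algebra $\mathfrak g$ of real holomorphic Killing fields of $\omega$ that spans $T_o$;
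* a *linearization* of $\alpha$, that is, a linear map $Y\mapsto f_Y$ from $\mathfrak g$ to holomorphic germs such that
$$Y\alpha=\operatorname{Re}f_Y,\qquad f_{[Y,Y']}=Yf_{Y'}-Y'f_Y .$$

We may add pluriharmonic functions to $\phi$ and $\alpha$: adding $\operatorname{Re}F$ to $\alpha$ adds $YF$ to $f_Y$. By transitivity, the data are real analytic and the $q_j$ are constant.

**Theorem 2.** *For every homogeneous datum, $Q_{\phi,\alpha}$ is a polynomial in $k$.*

A locally homogeneous Kähler metric has a transitive algebra of holomorphic Killing germs. This is Singer's theorem [Si]; see [CN] for the Hermitian version. The function $-\epsilon\log\det(\phi_{i\bar j})$ is linearized by $f_Y=2\epsilon\sum_i\partial_{z_i}(Yz_i)$. Hence Theorem 2 implies Theorem A.

We prove Theorem 2 by induction on $n$, starting from $Q=1$ when $n=0$.

### 3.1. Preliminaries

**(a) Isotropy.** Let $\mathfrak h$ be the isotropy algebra at $o$. The map $Y\mapsto(Y_o,\nabla Y_o)$ embeds $\mathfrak g$ in $T_o\oplus\mathfrak u(T_o)$, equivariantly for $\mathfrak h$. So $\mathfrak h$ acts on $\mathfrak g$ by skew operators, and it acts faithfully on $\mathfrak g/\mathfrak h$. The Killing form is therefore negative definite on $\mathfrak h$, and every abelian ideal meets $\mathfrak h$ trivially.

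**(b) Coordinates.** Let $\mathfrak a$ be an $\omega$-isotropic subspace of an abelian ideal. Then $J\mathfrak a\perp\mathfrak a$. So there are holomorphic coordinates $(w,x)$ in which $\mathfrak a$ is spanned by the fields $Y_i=\partial/\partial\operatorname{Re}w_i$.

Write $Y_i\phi=\operatorname{Re}F_i$ with $F_i$ holomorphic. The differences $\partial_{w_i}F_j-\partial_{w_j}F_i$ are imaginary constants proportional to $\omega(Y_i,Y_j)$, so they vanish. Thus $F_i=\partial_{w_i}F$ for some $F$. After subtracting $\operatorname{Re}F$, we have $\phi=\phi(y,x)$.

**(c) Splitting.** Let $\mathfrak u$ be an abelian ideal, and let $X$ be the local leaf space of $\mathfrak u+J\mathfrak u$. Let $\mathfrak g_1\supset\mathfrak u$ be a subalgebra whose elements acting trivially on $X$ all lie in $\mathfrak u+\mathfrak h$. Then the map from $\mathfrak g_1/\mathfrak u$ onto its image in the vector fields on $X$ has a Lie algebra section.

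Indeed, an element of the kernel has a representative $Y\in\mathfrak h$, which is skew on $\mathfrak u$. If $Y$ acts trivially on $\mathfrak u$, then it is nilpotent and skew on $T_o$, so $Y=0$. The trace form of the representation $\mathfrak u$ is thus definite on the kernel. The orthogonal complement of the kernel is a complementary ideal.

**Lemma 3.** *Suppose that $\mathfrak g=\mathfrak g_0\ltimes\mathfrak u$, where $\mathfrak u$ is an abelian ideal with complex orbits of dimension $m$. Suppose also that $\iota_Y\partial\bar\partial\alpha=0$ for $Y\in\mathfrak u$. Then $Q_{\phi,\alpha}=k^mQ''$, where $Q''$ is the series of a homogeneous datum of dimension $n-m$.*

*Proof.* Apply (b) to a Lagrangian subspace of $\mathfrak u$. The $\mathfrak u$-orbits are the fibres $x=\text{const}$, and $\exp\mathfrak u$ acts by maps $(w,x)\mapsto(w+b(x),x)$. Hence $h=h(x)$. We may take $\alpha=\alpha(x)$. Then all the $\ell_j$ vanish, and $\beta=\beta(x)$.

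The group $\exp\mathfrak u$ fixes $x$ and is transitive on $\xi$. By (3), $\omega_\xi$ is independent of $\xi$. Being the quotient metric, it is $\mathfrak g$-invariant.

The holomorphic cocycle $f_Y-\sum_i\partial_{w_i}(Yw_i)$ has real part $Y\beta$, so it depends only on $x$. Restrict it to $\mathfrak g_0\cong\mathfrak g/\mathfrak u$ and use (c). This gives a homogeneous datum on $X$. Now apply the last part of Lemma 1. ∎

### 3.2. Unimodular algebras

Alexakis and Hirachi [AH, §§1.2, 2.2] proved the universal identity
$$a^1_j(\omega)\,\omega^n=C_{n,j}\operatorname{Td}_j(\omega)\wedge\omega^{n-j}+d\Theta_j(\omega).$$
Here $C_{n,j}$ is a constant, $\operatorname{Td}_j$ is the Todd form, and $\Theta_j$ is a form constructed naturally from the metric. The first term is absent for $j>n$.

Suppose that $\mathfrak g$ is unimodular. An invariant vector field corresponds to some $Y\in\mathfrak g$ normalizing $\mathfrak h$. Its divergence is $\pm(\operatorname{tr}_{\mathfrak g}\operatorname{ad}Y-\operatorname{tr}_{\mathfrak h}\operatorname{ad}Y)$. The first trace vanishes by unimodularity. The second vanishes because the Killing form is definite on $\mathfrak h$. So all invariant $(2n-1)$-forms are closed.

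Put $\eta=\frac i2\partial\bar\partial(\alpha+\log\det(\phi_{i\bar j}))$ and $\omega_t=\omega+t\eta$. These forms are invariant, so $\omega_t^n/\omega^n$ is constant in space. Up to a constant factor, $e^{-k\phi-\alpha}$ is therefore the $\epsilon=1$ weight of the metric $\omega_{1/k}$. Uniformity in (1) gives
$$Q_{\phi,\alpha}(k)\,\omega^n\sim\sum_jk^{n-j}a_j^1(\omega_{1/k})\,\omega_{1/k}^n .$$

The forms $\Theta_j(\omega_t)$ are invariant. So are the transgression forms for $\operatorname{Td}_j(\omega_t)-\operatorname{Td}_j(\omega)$. Their contributions vanish, which leaves
$$Q_{\phi,\alpha}(k)\,\omega^n=\sum_{j\le n}C_{n,j}\operatorname{Td}_j(\omega)\wedge(k\omega+\eta)^{n-j}.$$
This is a polynomial in $k$.

### 3.3. An isotropic ideal

From now on $\mathfrak g$ is not unimodular. We claim that it has a nonzero isotropic abelian ideal.

Suppose not, and let $\mathfrak n$ be the nilradical. The form $\omega_o$ is a 2-cocycle on $\mathfrak g$. By the cocycle identity, the intersection of $[\mathfrak n,\mathfrak n]$ with the centre of $\mathfrak n$ is isotropic. So it is zero, and $\mathfrak n$ is abelian.

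The same identity now shows that $\omega_o|_{\mathfrak n}$ is $\mathfrak g$-invariant. Its kernel is an isotropic ideal, so it is nondegenerate. Thus $\mathfrak g$ acts on $\mathfrak n$ with trace zero. Since $\mathfrak g/\mathfrak n$ is reductive, $\mathfrak g$ is unimodular, a contradiction.

Choose such an ideal $\mathfrak a$ of minimal dimension $r\ge1$. Then $\mathfrak g$ acts irreducibly on $\mathfrak a$. Take coordinates as in (b). The same argument normalizes $\alpha$ so that $f_Y=0$ for $Y\in\mathfrak a$. Since $\mathfrak a$ is an ideal, every $f_Y$ then depends only on $x$.

The local transformations $\gamma$ generated by $\mathfrak g$ have the form (2). They act transitively on $(\xi,x)$ and satisfy (3). Moreover,
$$\alpha\circ\gamma-\alpha\ \text{ and }\ \beta\circ\gamma-\beta\ \text{ are pluriharmonic functions of $x$ alone}.\tag{4}$$

The substitution $y\mapsto Ay+\operatorname{Im}b(x)$ shows that the $\ell_j$ are invariant, hence constant. By (3) and (4), $Q'$ is independent of $(\xi,x)$. So Lemma 1 applies.

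The stabilizer $\mathfrak g_{\xi_0}$ of $\xi_0$ is transitive on $X$ and preserves $\omega_{\xi_0}$. Let $A_Y$ be the infinitesimal form of $A$. The cocycle $f_Y-\operatorname{tr}A_Y$ on $\mathfrak g_{\xi_0}/\mathfrak a$ has real part $Y\beta(\xi_0,\cdot)$. By (c), we obtain a homogeneous datum on $X$. Its algebra $\mathfrak g'$ is the image of $\mathfrak g_{\xi_0}$. By induction, **$Q'$ is a polynomial**.

It remains to compute $\mathcal J$.

### 3.4. The range of $\xi$

Let $\mathfrak g_x$ be the stabilizer of $x\in X$. Let $G$ and $G_x$ be the connected groups of affine maps of $\xi$-space generated by $\mathfrak g$ and $\mathfrak g_x$. The orbit $\mathcal O_x=G_x\xi_0$ is open.

For $Y\in\mathfrak g_x$, the function $Yu(\cdot,x)$ is affine, by (3). Solving these linear equations shows that $d_\xi u$ is rational in $\xi$ and regular on $\mathcal O_x$. Thus $D^2_\xi u$ is a $G_x$-invariant Hessian metric on $\mathcal O_x$, and it is complete.

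Shima [Sh] proved that the universal cover of a connected homogeneous Hessian manifold is affinely isomorphic to a convex domain. So $\mathcal O_x$ is convex, and $u(\cdot,x)$ extends to it.

Choose $\gamma(x)$ analytic in $x$, taking $(\xi_0,x_0)$ to $(\xi_0,x)$, with $\gamma(x_0)=1$. Then $\mathcal O_x=\gamma(x)\mathcal O_{x_0}$. By (3), there are analytic $b_0,b_1$ such that
$$u(\xi,x)=u(\gamma(x)^{-1}\xi,x_0)+\langle\xi,b_1(x)\rangle+b_0(x)\qquad(\xi\in\mathcal O_x).\tag{5}$$

**Lemma 4.** *The domain $\mathcal O=\mathcal O_x$ is independent of $x$, and hence is $G$-invariant.*

*Proof.* We first show that $u(\cdot,x)\to+\infty$ at each boundary point of $\mathcal O_x$. Let $v(t)$, $0\le t<1$, be its restriction to a segment ending on the boundary. Homogeneity gives $|v'''|\le C(v'')^{3/2}$, so $(v'')^{-1/2}$ is Lipschitz. By completeness, $(v'')^{-1/2}\to0$ as $t\to1$. Hence $v''\ge c(1-t)^{-2}$ and $v\to+\infty$. For a convex function, this radial limit implies the unrestricted limit.

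Next, the identity $\gamma^*\omega_{\gamma\xi}=\omega_\xi$ at $x$, for $\gamma\in\exp\mathfrak g_x$, continues analytically in $\xi$. So $\omega_\xi(x)>0$ for all $\xi\in\mathcal O_x$.

Fix $\xi\in\mathbb R^r$, and set $-u(\xi,x)=-\infty$ when $\xi\notin\mathcal O_x$. By (5) and the preceding paragraphs, this function of $x\in X_0$ is plurisubharmonic or identically $-\infty$. If $\xi\notin\overline{\mathcal O_x}$ for some $x$, it equals $-\infty$ on an open set, hence everywhere. So $\mathcal O_{x'}\subset\overline{\mathcal O_x}$ for all $x,x'$. These open convex sets therefore coincide. ∎

From now on $u(\xi)$ and $\alpha(\xi)$ denote restrictions to $x=x_0$. For $Y\in\mathfrak g_{x_0}$, both $Y\alpha$ and $Y\log p$ are constant, by (3) and (4). So $d\alpha$ and $d\log p$ are rational and $G_{x_0}$-invariant.

Let $H$ be the identity component of the real algebraic group of affine maps preserving $D^2u$, $d\alpha$ and $d\log p$. It contains $G_{x_0}$. It preserves $\mathcal O$, because Killing fields of a complete metric are complete. Thus $H$ acts transitively on $\mathcal O$ with compact stabilizers.

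The directions of the full lines in $\mathcal O$ form a $G$-invariant subspace. By irreducibility, either $\mathcal O=\mathbb R^r$ or $\mathcal O$ contains no line.

### 3.5. The case $\mathcal O=\mathbb R^r$

The group $H$ is a semidirect product of a reductive group and a unipotent group. By complete reducibility, the reductive factor fixes a point of $\mathbb R^r$, so it is compact. Hence $H$ preserves Lebesgue measure, and $\det D^2u$ is constant.

By the Jörgens–Calabi–Pogorelov theorem, a smooth convex function on $\mathbb R^r$ with constant positive Hessian determinant is quadratic. So $u$ and $\phi(\cdot,x_0)$ are quadratic.

For $F=\alpha$ or $F=\log p$, both $|dF|^2$ and $\Delta F$ are constant in the Euclidean metric $D^2u$. Bochner's formula gives $D^2F=0$, so $\alpha$ and $\log p$ are affine. By (5), $p$ is a polynomial, so it is constant.

Lemma 1 now gives $Q_{\phi,\alpha}=k^rQ'$, which is a polynomial.

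### 3.6. The case where $\mathcal O$ contains no line

**Step 1: $\mathcal O$ is a symmetric cone.**

The group $G$ contains no translations. Its Lie algebra is thus isomorphic to its linear part, which is irreducible and hence reductive.

The group $G$ has a fixed point. In the semisimple case this follows from Whitehead's lemma. Otherwise, a nonzero central vector field has invertible linear part by Schur's lemma, so it has a unique zero. We move the fixed point to $0$ by adding a linear function of $y$ to $\phi$. Note that $0\notin\mathcal O$.

The volume of $\mathcal O\cap(2\xi-\mathcal O)$ is finite and positive for $\xi\in\mathcal O$, and it tends to zero at the boundary. So $G$ does not preserve volume, and the centre of its Lie algebra is nonzero.

By Schur's lemma, a central element is a real scalar or has the form $a+bI$ with $I^2=-1$ and $b\ne0$. In the latter case $G$ contains a negative scalar, which forces $0\in\mathcal O$. So $G$ contains the dilations, and $\mathcal O$ is a cone.

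An open convex cone without lines that has a transitive reductive linear group is symmetric (Koszul–Vinberg; see [V2] and the proof of [FK, Theorem III.3.1]). Hence $\mathcal O$ is the cone of a simple Euclidean Jordan algebra with unit $\mathbf e=\xi_0$. Let $\rho$ be its rank and $\mu$ its Peirce constant, so that $r=\rho+\mu\rho(\rho-1)/2$. We identify the algebra with its dual by the trace form.

By [V1], the identity component of a real algebraic group is the product of a compact group and a connected triangular group. Also, maximal connected triangular subgroups are conjugate. A compact group fixes a point of $\mathcal O$. It follows that $H$ contains the simply transitive triangular group $T$ of some Jordan frame $\mathbf e_1,\dots,\mathbf e_\rho$.

We use these facts from [FK, Chapters VI–VII].

* The power functions $\Delta_\lambda$ are products of powers of the principal minors, with $\Delta_\lambda(\sum\tau_i\mathbf e_i)=\prod\tau_i^{\lambda_i}$.
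* The positive characters of $T$ are $\chi_\lambda(t)=\Delta_\lambda(t\mathbf e)$.
* We have $\det t=\chi_\sigma(t)$, and the left and right Haar measures satisfy $d_lt=\chi_\varpi(t)\,d_rt$, where
$$\sigma_i=1+\tfrac\mu2(\rho-1),\qquad\varpi_i=\tfrac\mu2(\rho+1-2i).$$
* Gindikin's formula holds for $\tau_i>0$ and large $\lambda_i$:
$$\int_Te^{-\langle t\mathbf e,\sum\tau_i\mathbf e_i\rangle}\chi_\lambda(t)\,d_lt=c\prod_i\Gamma\big(\lambda_i-\tfrac\mu2(i-1)\big)\,\tau_i^{-\lambda_i}.\tag{6}$$

For $Y\in\operatorname{Lie}T$, the function $Yu$ is affine. The Euler field $E$ is central in $\operatorname{Lie}T$. After translating $y$, we may assume that $Eu$ is constant. Then $E(Yu)=0$, so every $Yu$ is constant. Consequently, for some $s,\kappa,\delta\in\mathbb R^\rho$,
$$e^{-u}=c\Delta_s,\qquad e^{\alpha}=c\Delta_\kappa,\qquad p=c\Delta_\delta .$$
Convexity gives $s_i>0$, and $y_0=\nabla u(\mathbf e)=-\sum s_i\mathbf e_i$. Put $m=\sum\delta_i$.

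**Step 2: evaluation of $\mathcal J$.**

We may extend the integrals defining $W_k(\cdot,x_0)$ and $\mathcal J$ to the whole cones $-\mathcal O$ and $\mathcal O$. The relative errors are exponentially small, because the phases are strictly concave and the extended integrals converge for large $k$.

Let $\Lambda(\lambda)$ be the integral (6) with $\tau_i=ks_i$. The point $y=t^*y_0$ corresponds to $\xi=t^{-1}\mathbf e$. At this point,
$$e^{-k\phi-\alpha}=c\,e^{-k\phi(y_0,x_0)}\chi_{ks+\kappa}(t),\qquad dy=c\,\chi_\sigma(t)\,d_rt .$$
Hence
$$W_k(\mathbf e,x_0)=c\,e^{-k\phi(y_0,x_0)}\Lambda(ks+\kappa+\sigma-\varpi),\qquad W_k(t\mathbf e,x_0)=\frac{W_k(\mathbf e,x_0)}{\chi_{ks+\kappa+\sigma}(t)}.$$
For $\xi=t\mathbf e$ we have $d\xi=c\,\chi_\sigma(t)\,d_lt$. Therefore
$$\mathcal J(k)\sim c\,k^r\frac{\Lambda(ks+\kappa+2\sigma+\delta)}{\Lambda(ks+\kappa+\sigma-\varpi)}=c\,k^{-m}\prod_i\frac{\Gamma(ks_i+\kappa_i'+\nu_i)}{\Gamma(ks_i+\kappa'_i)},\tag{7}$$
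where
$$\kappa_i'=\kappa_i+1+\tfrac\mu2(i-1),\qquad \nu_i=\delta_i+1+\mu(\rho-i).$$

**Step 3: each $\nu_i$ is a positive integer.**

By (5), $\omega_\xi=B_\xi+R_\xi$, where $B_\xi$ is linear in $\xi$, and $R_\xi$ is rational and homogeneous of degree $0$ in $\xi$.

Use the Gauss decomposition in $\operatorname{Aut}(\mathcal O)$ to write
$$\gamma(x)^{-1}=t(x)\,m_0(x)\exp Y(x),\qquad Y=\sum_{i<j}Y_{ij},\qquad Y(x_0)=0 .$$
Here $t(x)\in T$, and $m_0(x)$ fixes the frame. Each $Y_{ij}$ lies in a root space opposite to $T$, of real dimension $\mu$. The first two factors change $\log\Delta_s$ only by a function of $x$.

Put $F(Y)=\log\Delta_s(\exp(Y)\mathbf e)$. Then $dF(0)=0$, since $Y\mathbf e$ is off-diagonal. For $\xi=\sum\tau_i\mathbf e_i$, conjugating by the diagonal subgroup of $T$ gives
$$\log\Delta_s(\exp(Y)\xi)=\log\Delta_s(\xi)+F\Big(\sum_{i<j}\sqrt{\tau_j/\tau_i}\;Y_{ij}\Big).$$
The Levi form of this function at $x_0$ is
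$$\sum_{i<j,\ i'<j'}\sqrt{\frac{\tau_j\tau_{j'}}{\tau_i\tau_{i'}}}\;F''(0)(\partial Y_{ij},\bar\partial Y_{i'j'}).$$
It is rational in $\tau$. The terms with $(i,j)\ne(i',j')$ have a nonintegral exponent, so they cancel. The matrix of $\omega_\xi(x_0)$ thus has the form
$$C_0+\sum_i\tau_iB_i+\sum_{i<j}\frac{\tau_j}{\tau_i}C_{ij},\qquad\operatorname{rank}C_{ij}\le\mu .$$
Its determinant is a Laurent polynomial with a pole of order at most $\mu(\rho-i)$ in $\tau_i$. This determinant equals $c\prod\tau_i^{\delta_i}$. So $\delta_i\in\mathbb Z$ and $\nu_i\ge1$.

**Step 4: $k^m$ divides $Q'$.**

Put $B=B_{\mathbf e}$ and $R=R_{\mathbf e}$. For all $\lambda>0$, the form $\omega_{\lambda\mathbf e}=\lambda B+R$ is positive, and its determinant at $x_0$ is $c\lambda^m$. Simultaneous diagonalization gives $B,R\ge0$ and
$$T_{x_0}X=\ker B\oplus\ker R,\qquad\dim_{\mathbb C}\ker R=m .$$
In particular $m\ge0$, and we may assume $m>0$. The algebra $\mathfrak g'$ preserves both $B$ and $R$, because $\mathfrak g_{\mathbf e}$ fixes every $\lambda\mathbf e$.

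Choose $Z\in\mathfrak g_{x_0}$ with $Z\mathbf e=\mathbf e$, and let $\gamma_t$ be its flow on $X$. By (3),
$$\gamma_t^*R=R,\qquad\gamma_t^*B=e^{-t}B .$$
So $d\gamma_t(x_0)$ is unitary on $\ker B$, and is $e^{-t/2}$ times a unitary map on $\ker R$.

The difference $\beta(\lambda\xi,x)-\beta(\xi,x)$ depends only on $\lambda$. This holds for $x=x_0$ by Step 1, and for all $x$ by (4). Using (4) again, $\gamma_t$ preserves $\partial\bar\partial\beta(\mathbf e,\cdot)$. Since $d\gamma_t(x_0)$ contracts $\ker R$ and is bounded for $t\ge0$, this form annihilates $\ker R$ at $x_0$. By homogeneity it does so everywhere.

The field $Z$ normalizes $\mathfrak g_{\mathbf e}$, so $\operatorname{ad}Z$ is a derivation of $\mathfrak g'$. The isotropy algebra $\mathfrak h'$ embeds in $\mathfrak u(\ker B)\oplus\mathfrak u(\ker R)$, so the eigenvalues of $\operatorname{ad}Z$ on $\mathfrak h'$ are imaginary. On $\mathfrak g'/\mathfrak h'=\ker B\oplus\ker R$, their real parts are $0$ and $\frac12$ respectively.

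Grading by real parts gives $\mathfrak g'=\mathfrak g'_0\oplus\mathfrak g'_{1/2}$. Since there is no part of degree $1$, $\mathfrak g'_{1/2}$ is an abelian ideal. Its orbits have the complex tangent spaces $\ker R$. Lemma 3 gives $Q'=k^mQ''$, and $Q''$ is a polynomial by induction.

**Conclusion.** By Lemma 1 and (7),
$$Q_{\phi,\alpha}(k)=c\,Q''(k)\prod_{i=1}^\rho\prod_{l=0}^{\nu_i-1}(ks_i+\kappa_i'+l).$$
This is a polynomial. Theorem 2 and Theorem A are proved. ∎

## 4. Proof of Theorem B and Corollary C

Rescale $g$ into the Fubini–Study class. In homogeneous coordinates,
$$\omega=\tfrac i2\partial\bar\partial\log F(|z_0|^2,\dots,|z_n|^2),$$
where $F(t_0,\dots,t_n)$ is positive and homogeneous of degree one on $\mathcal C=\mathbb R_{\ge0}^{n+1}\setminus\{0\}$. After a diagonal automorphism, $F=1$ at each standard basis vector. We show that $\Sigma=\{F=1\}$ lies in a hyperplane.

**Step 1: regularity.**

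Counting weights, $a_j^\epsilon=\lambda_j\Delta^{j-1}\mathrm{Scal}$ plus terms of lower differential order. As in [LT, Theorem 3.1], we find $\lambda_j$ by varying the flat potential in a direction $\psi$.

The variation of the logarithm of the left side of (1) is
$$(e^{\Delta/k}-1)(k\psi-\epsilon\Delta\psi)-\Delta\psi,\qquad\Delta=\sum\partial_i\bar\partial_i .$$
The variation of the scalar curvature is $-\Delta^2\psi$. Hence
$$\lambda_j=\frac\epsilon{j!}-\frac1{(j+1)!}\ne0\qquad(j\ge1).$$

So $a_j^\epsilon=0$ is an analytic elliptic equation for the potential. Smooth solutions of such equations are real analytic [Mo]. By torus invariance, $F$ is real analytic near every point of $\mathcal C$.

Moreover, **$\partial_iF>0$ everywhere on $\mathcal C$**. If some coordinate other than $z_i$ is nonzero, this holds because $\log F$ is radial and strictly subharmonic in $z_i$. On the $i$-th axis it follows from homogeneity.

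**Step 2: the moments are rational functions of $k$.**

In the chart $z_0=1$, put $x_i=|z_i|^2$, $\phi(x)=\log F(1,x)$ and $w=(\det g)^\epsilon$. For $m\in\mathbb N^n$, define
$$I_m(k)=\int_{\mathbb R_+^n}x^me^{-k\phi(x)}w(x)\,dx .$$
The square-integrable monomials form an orthogonal basis. Thus (1) reads
$$\sum_m\frac{x^m}{I_m(k)}=e^{k\phi}\big(P(k,x)+O(k^{-\infty})\big),\qquad P=(\det g)^{1-\epsilon}\sum_ja_j^\epsilon k^{n-j}.$$
By hypothesis, $P$ is a Laurent polynomial in $k$. So is the Taylor coefficient $c_m(k)=[x^m](Pe^{k\phi})$. The expansion holds with all derivatives, so
$$1/I_m(k)=c_m(k)+O(k^{-\infty}).$$

Write $x=r\theta$, with $\theta$ in the standard simplex. Since $\partial_r\phi>0$, the equation $\phi(r\theta)=\tau$ defines an analytic function $r(\tau,\theta)$ for $\tau\ge0$. Hence
$$I_m(k)=\int_0^\infty e^{-k\tau}v_m(\tau)\,d\tau,\qquad v_m(\tau)=\int\theta^mr^{|m|+n-1}w(r\theta)\,\partial_\tau r\,d\theta,$$
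where $v_m$ is analytic on $[0,\infty)$.

The rational function $1/c_m$ vanishes at infinity, so it is the Laplace transform of an exponential polynomial. By Watson's lemma, that exponential polynomial has the same Taylor series at $0$ as $v_m$. By analyticity the two coincide. Therefore
$$I_m(k)=1/c_m(k)\quad\text{for all large real }k.\tag{8}$$

**Step 3: poles of the moments.**

Put $s=e^{-\tau}$ and $R=sr$, so that $F(s,R\theta)=1$. The function $R(s,\theta)$ is analytic for $0\le s\le1$. We have $R(0,\theta)>0$, and $R_s<0$ by Step 1.

Comparison with the Fubini–Study volume form shows that $w(x)=\mathcal W(1,x)$, where $\mathcal W$ is positive, analytic on $\mathcal C$, and homogeneous of degree $-(n+1)\epsilon$. Put $b=n-(n+1)\epsilon$. Then
$$I_m(k)=\int_0^1s^{k-|m|-b-1}A_m(s)\,ds,$$
where
$$A_m(s)=\int\theta^mR^{|m|+n-1}(R-sR_s)\,\mathcal W(s,R\theta)\,d\theta .$$
So the meromorphic continuation of $I_m$ has residue $A_m^{(j)}(0)/j!$ at $k=|m|+b-j$.

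Fix $j\ge0$. As $|m|\to\infty$,
$$A_m^{(j)}(0)=\int\theta^mR^{|m|+n}\,\mathcal W\,\Big[\big(|m|R_s/R\big)^j+O(|m|^{j-1})\Big]\Big|_{s=0}d\theta .$$
The error is uniform in $\theta$, and $R_s/R\le-c$ on the simplex. The bracket therefore has constant sign for large $|m|$, and the residue is nonzero. By (8),
$$c_m(|m|+b-j)=0\qquad\text{for }|m|\ge m_0(j).\tag{9}$$

**Step 4: $\Sigma$ is the graph of a polynomial.**

Near $x=0$, use the coordinates $u_i=x_ie^{-\phi(x)}$, and regard $s=e^{-\phi}$ as a function of $u$. Then $(s(u),u)$ parametrizes $\Sigma$ near $(1,0,\dots,0)$.

Write $\bigwedge dx_i/x_i=J(u)\bigwedge du_i/u_i$, where $J$ is analytic and $J(0)=1$. Choose $N\ge0$ such that
$$k^NP=\sum_{l=0}^Dp_lk^l,\qquad p_D(0)\ne0 .$$

For $k=|m|+b-j$ we have $e^{k\phi}x^{-m}=s^{j-b}u^{-m}$. Changing variables in Cauchy's formula for $c_m$ gives
$$k^Nc_m(k)=[u^m]L_j,\qquad L_j=\sum_l(E+b-j)^l\big(p_lJs^{j-b}\big),\qquad E=\sum u_i\partial_{u_i}.$$
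By (9), **every $L_j$ is a polynomial in $u$**.

On the other hand, $L_j=\Pi(j)s^j$, where $\Pi$ is a polynomial in $j$ whose coefficients are analytic germs. Its degree is exactly $D$, because its top coefficient $(Es/s-1)^Dp_DJs^{-b}$ is nonzero at $0$.

We finish with Fatou's classical argument for recurrent sequences. Over the field of meromorphic germs, the sequence $(L_j)$ has minimal recurrence polynomial $(\lambda-s)^{D+1}$. So the Hankel matrices $H_j=(L_{j+a+a'})_{0\le a,a'\le D}$ satisfy
$$\det H_j=s^{(D+1)j}\det H_0\ne0 .$$
The coefficients of the recurrence solve a linear system with matrix $H_0$ and polynomial right side. They are therefore rational in $u$, and so is $s$. Since $s^{(D+1)j}\det H_0$ is a polynomial for every $j$, unique factorization shows that $s$ is a polynomial.

**Step 5: conclusion.**

The hypersurface $\Sigma$ is connected and analytic. Applying Step 4 in each of the $n+1$ charts gives polynomials
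$$P_i=t_i-f_i(t_0,\dots,\widehat{t_i},\dots,t_n)$$
that vanish on $\Sigma$. Substituting $t_i=f_i$ shows that $P_i$ divides every polynomial vanishing on $\Sigma$. So the $P_i$ are all proportional, and every $\partial_iP_0$ is constant.

Thus $\Sigma$ lies in a hyperplane, and $F=t_0+\dots+t_n$. This proves Theorem B. ∎

**Proof of Corollary C.** Let $\varrho$ be a plurisubharmonic defining function of $\Omega$, and let $z\in\partial\Omega$. Hopf's lemma, applied to $\zeta\mapsto\varrho(\zeta z)$, shows that the radial field is transverse to $\partial\Omega$. The square of the Minkowski functional of $\Omega$ is therefore a smooth, torus-invariant Hermitian metric on $\mathcal O(-1)\to\mathbb{CP}^{N-1}$. Its circle bundle is $\partial\Omega$.

Strong pseudoconvexity says that the dual metric is positive. By the criterion of [EXX1], $a_j^0\equiv0$ for $j\ge N+1$. The proof of Theorem B then shows that the squared Minkowski functional is $\sum c_i|z_i|^2$. ∎
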